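\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Qn}{\mathbf{Q}_{Q}(\mathbb{R}^{n})}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Stationary functions without conformal invariance]
{Interior continuity of stationary multiple-valued functions without conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49Q20; Secondary 35B65, 35J50, 58E20}
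\keywords{Multiple-valued functions, stationary points, anisotropic energies, interior continuity}

\begin{abstract}
We consider multiple-valued functions on a domain in $\R^m$ that are critical, under range-variations and domain-variations, for an arbitrary uniformly elliptic convex integrand homogeneous of degree $m$. We prove that they are H\"older continuous in the interior. For $m=2$ the result extends to every quadratic integrand satisfying the strict Legendre--Hadamard condition; earlier theorems required either the Dirichlet integral or minimality. The proof compares a function with its own dilations, and uses neither a Hopf differential nor a monotonicity formula. The same idea removes conformal invariance from the theorems of Gr\"uter and Schoen: planar stationary points of anisotropic energies, with values in any closed manifold, are H\"older continuous. Examples show that scale invariance cannot be dropped. In particular, in high dimensions there are unbounded stationary two-valued functions for quadratic integrands arbitrarily close to the Dirichlet integrand.
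\end{abstract}

\maketitle

\section{Introduction}

Almgren \cite{Alm00} introduced multiple-valued functions as a linear model for a minimal surface near a plane of higher multiplicity, and proved that minimizers of their Dirichlet integral are H\"older continuous; see also \cite{DS11}. Two hypotheses of this theorem limit its geometric use. The first is the integrand. In higher codimension, linearizing an elliptic parametric integrand other than area leads to a general elliptic quadratic form. Mattila \cite{Mat83} studied such forms and proved the H\"older continuity of minimizers on planar domains; see \cite{DFS11} for the related semicontinuity theory. The second hypothesis is minimality. Lin \cite{Lin14} proved that, on a planar domain, continuity already holds for the critical points of the Dirichlet integral under variations of both the range and the domain. Hirsch and Spolaor \cite{HS24} improved this to H\"older continuity and showed that range-variations alone do not suffice. Lee \cite{Lee26} recently obtained H\"older continuity in all dimensions.

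These results on critical points depend on special features of the Dirichlet integral. The proofs in \cite{Lin14,HS24} make the function conformal by means of its holomorphic Hopf differential, and then use Gr\"uter's monotonicity formula in the range \cite{Gr81}. The proof in \cite{Lee26} uses the monotonicity formula in the domain and the subharmonicity of sums of ordered sheets. The single-valued theory has the same limitation. Morrey's continuity theorem for planar minimizers \cite{Mor66} allows general integrands, but the theorems of Gr\"uter \cite{Gr81,Gr86} and Schoen \cite{Sch84} on stationary points concern conformally invariant ones. So do those of H\'elein \cite{Hel91} and Rivi\`ere \cite{Riv07}, which dispense with domain-variations. For a general elliptic integrand there is no holomorphic Hopf differential and no maximum principle, and even local boundedness has to be proved.

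In this article we show that invariance under dilations is enough. Theorem \ref{thm:main} states that if $F$ is elliptic and homogeneous of degree $m$, then every stationary point of
\[
\int_\Omega\sum_{i=1}^Q F(Df_i)\,dx,\qquad \Omega\subset\R^m,
\]
is H\"older continuous. For $m=2$ this removes both of Almgren's hypotheses at once (Corollary \ref{cor:LH}). For $m\ge3$ it is, to our knowledge, new even when $F(P)=|P|^m$. Theorem \ref{thm:single} treats single-valued planar maps and integrands $F(u,Du)$. It contains the continuity theorems of Gr\"uter and Schoen, and applies to anisotropic energies of maps into manifolds, such as the Oseen--Frank energy and Finsler energies. Theorem \ref{thm:examples} shows that both results fail without scale invariance. In particular, Lee's theorem does not extend to Mattila's integrands in any dimension $m\ge6$. Our examples are stationary; we do not decide whether they are minimizing, nor what happens for quadratic integrands when $3\le m\le5$.

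The proof has two parts. Write a punctured ball as a half-cylinder, so that dilations become translations. A discontinuity is then a slow drift of the sheets along the cylinder. In the first part, the domain-variations give a Pohozaev identity on each cross-section, which is incompatible with a nonzero gradient that is constant along the cylinder. This use of the identity goes back to Sacks and Uhlenbeck \cite{SU81}.

In the second part we must show that the gradient is nearly constant along the cylinder. This is the main difficulty, because most of the energy may lie in many small regions where sheets collide, and the sheets of $f$ cannot be matched globally with those of a dilate of $f$. We avoid matching them. We test the equations with a function of the differences of \emph{all} pairs of sheets, in the spirit of Kruzhkov's doubling of variables \cite{Kru70}. The function grows slightly less than linearly, as in the estimates of Boccardo and Gallou\"et \cite{BG89}. It follows that nearby sheets have nearly equal gradients, with a gain of a power of the length of the cylinder. This gain is the content of the key lemma (Lemma \ref{lem:key}), and it is just what is needed to sum the drift. For Theorem \ref{thm:single} we replace this step by a duality argument of Stampacchia type \cite{Sta65}.

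\section{Preliminaries}

We follow the notation of \cite{Lin14}. The space $\Qn$ consists of the sums $\sum_{i=1}^Q[\![p_i]\!]$ of $Q$ Dirac masses in $\R^n$, with the metric
\[
\G\Big(\sum_i[\![p_i]\!],\sum_i[\![q_i]\!]\Big)=\min_\sigma\Big(\sum_i|p_i-q_{\sigma(i)}|^2\Big)^{1/2},
\]
where $\sigma$ ranges over permutations. We write $|p|=\G(p,Q[\![0]\!])$. Let $\boldsymbol\xi$ be Almgren's bi-Lipschitz embedding of $\Qn$ into a Euclidean space, and let $\Y_p(\Omega,\Qn)$ be the set of $f$ with $\boldsymbol\xi\circ f\in W^{1,p}(\Omega)$. Such an $f=\sum_i[\![f_i]\!]$ has an approximate differential $\sum_i[\![Df_i]\!]$ almost everywhere, and $|Df|=(\sum_i|Df_i|^2)^{1/2}$ is comparable to $|D(\boldsymbol\xi\circ f)|$. If $\Theta\in C^1(\R^n)$ is Lipschitz, then $\sum_i\Theta(f_i)\in W^{1,p}$, with derivative $\sum_iD\Theta(f_i)Df_i$. For these facts see \cite[Chapter 2]{DS11}.

Open balls are denoted by $\U_r(x)$, and $\Sp$ is the unit sphere of $\R^m$, $m\ge2$. A dot denotes the Euclidean product of vectors or matrices. The letters $c,C$ denote positive constants depending only on $m,n,Q$ and the ellipticity constants $\nu,\Lambda$ below. Put
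\[
\mathcal P(x,r)=\int_{\U_r(x)}|Df(z)|\,|z-x|^{1-m}\,dz .
\]
The third statement of the next lemma is \cite[Proposition 2.12]{DS11}. The others follow by applying classical inequalities \cite[Chapter 7]{GT83} to $\boldsymbol\xi\circ f$.

\begin{lemma}\label{lem:sob}
Let $f\in\Y_m(\Omega,\Qn)$, where $\Omega\subset\R^m$ is open.
\begin{enumerate}
\item Every $w\in\Y_m(\Sp,\Qn)$ is continuous, and $\osc w\le C\|Dw\|_{L^m(\Sp)}$.
\item If $x,y$ are Lebesgue points of $\boldsymbol\xi\circ f$, $\rho=2|x-y|$ and $\U_\rho(x)\cup\U_\rho(y)\subset\Omega$, then $\G(f(x),f(y))\le C(\mathcal P(x,\rho)+\mathcal P(y,\rho))$.
\item If $\Omega=\U_1(0)$, then $\|\G(f,T)\|_{L^m}\le C\|Df\|_{L^m}$ for some $T\in\Qn$.
\item If $\int_{\U_\rho(x)}|Df|^m\le A\rho^{m\alpha}$ for all small balls, where $0<\alpha<1$, then $f$ has a representative in $C^{0,\alpha}_{\mathrm{loc}}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cluster}
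Given $T\in\Qn$ and $\lambda>0$, there are $\mu\in[\lambda,21^{Q-1}\lambda]$ and points $p_1,\dots,p_J\in\spt T$, at mutual distances greater than $10\mu$, such that every point of $\spt T$ is within $\mu/2$ of some $p_k$.
\end{lemma}

\begin{proof}
Start with all points of $\spt T$ and $\mu=\lambda$. If two of the chosen points are within $10\mu$ of each other, discard one and replace $\mu$ by $21\mu$. This preserves the covering property and can happen at most $Q-1$ times.
\end{proof}

Given a ball $\U_r(x_0)\subset\Omega$, we use the cylindrical coordinates
\[
x=x_0+re^{-t}\omega,\qquad t>0,\quad\omega\in\Sp,
\]
and write $g(t,\omega)=f(x)$. For any function $\varphi$ we put
\[
\nabla\varphi=|x-x_0|\,D\varphi=\nabla_{\Sp}\varphi-\partial_t\varphi\otimes\omega,
\]
where $\nabla_\Sp$ is the gradient along the sphere. Define
\[
N(t)=\Big(\int_\Sp\sum_i|\nabla g_i(t,\omega)|^m\,d\omega\Big)^{1/m},\qquad E(t)=\int_t^\infty N^m .
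\]
Since $dx=|x-x_0|^m\,dt\,d\omega$, we have
\begin{equation}\label{eq:P}
E(t)=\int_{\U_{re^{-t}}(x_0)}\sum_i|Df_i|^m\,dx,\qquad \mathcal P(x_0,re^{-t})\le C\int_t^\infty N .
\end{equation}
For almost every $t$ the slice $g(t,\cdot)$ belongs to $\Y_m(\Sp,\Qn)$ and has oscillation at most $CN(t)$. Integrating along the lines $\omega=\mathrm{const}$ therefore gives, for almost all $s<t$,
\begin{equation}\label{eq:drift}
\max_{\omega\in\Sp}\G(g(s,\omega),g(t,\omega))\le C\Big(N(s)+N(t)+\int_s^tN\Big).
\end{equation}

\section{The interior continuity}

\begin{definition}[scale-invariant elliptic integrands]\label{def:F}
A function $F\in C^1(\R^{n\times m})$ is a scale-invariant elliptic integrand if $F(sP)=s^mF(P)$ for $s>0$ and, for some $0<\nu\le\Lambda$, its gradient $a=DF$ satisfies
\begin{equation}\label{eq:ell}
\begin{aligned}
(a(P)-a(P'))\cdot(P-P')&\ge\nu(|P|+|P'|)^{m-2}|P-P'|^2,\\
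|a(P)-a(P')|&\le\Lambda(|P|+|P'|)^{m-2}|P-P'|.
\end{aligned}
\end{equation}
\end{definition}

In particular $mF(P)=a(P)\cdot P\ge\nu|P|^m$ and $|a(P)|\le\Lambda|P|^{m-1}$. No invariance under rotations of the domain or of the range is assumed.

\begin{definition}[stationary multiple-valued functions]\label{def:stat}
Let $F$ be a $C^1$ integrand with gradient $a$. A function $f$ is $F$-stationary in $\Omega$ if
\begin{equation}\label{eq:O}
\int_\Omega\sum_ia(Df_i)\cdot\big(D_x\psi(x,f_i)+D_u\psi(x,f_i)Df_i\big)\,dx=0
\end{equation}
for all $\psi\in C_c^\infty(\Omega\times\R^n,\R^n)$, and
\begin{equation}\label{eq:I}
\int_\Omega\sum_i\big(a(Df_i)\cdot(Df_i\,D\phi)-F(Df_i)\Div\phi\big)\,dx=0
\end{equation}
for all $\phi\in C_c^\infty(\Omega,\R^m)$.
\end{definition}

These are the first variations of the energy under the range-variations $\sum_i[\![f_i+s\psi(x,f_i)]\!]$ and the domain-variations $f(x+s\phi(x))$. For $F(P)=|P|^2$ one obtains the weakly stationary-harmonic functions of \cite{Lin14}.

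\begin{theorem}\label{thm:main}
Let $m\ge2$, let $F$ be a scale-invariant elliptic integrand on $\R^{n\times m}$, and let $f\in\Y_m(\Omega,\Qn)$ be $F$-stationary in the open set $\Omega\subset\R^m$. There are $\alpha\in(0,1)$ and $C$, depending only on $m,n,Q,\nu,\Lambda$, such that
\[
\int_{\U_\rho(x)}|Df|^m\le C\Big(\frac\rho r\Big)^{m\alpha}\int_{\U_r(x)}|Df|^m
\]
whenever $\U_r(x)\subset\Omega$ and $\rho\le r$. In particular $f$ has a representative in $C^{0,\alpha}_{\mathrm{loc}}(\Omega)$.
\end{theorem}

\begin{corollary}\label{cor:LH}
Let $m=2$ and let $F$ be a quadratic form on $\R^{n\times2}$ that is positive on matrices of rank one. Then every $F$-stationary $f\in\Y_2(\Omega,\Qn)$ is locally H\"older continuous.
\end{corollary}

\begin{proof}
For small $\epsilon>0$ the form $F-\epsilon|P|^2$ is nonnegative on matrices of rank one. Since $m=2$, it is the sum of a nonnegative form and a linear combination of $2\times2$ minors \cite[Theorem 5.25 and Lemma 5.27]{Dac08}. For a minor, the integrand of \eqref{eq:I} vanishes identically, and \eqref{eq:O} is the integral over the graph of $f$ of the differential of a compactly supported form. This integral is zero for Lipschitz $f$ by \cite[Theorem 2.1]{DS15}, and for $f\in\Y_2$ by Lipschitz approximation \cite[Proposition 2.5]{DS11}. So $f$ is stationary for a positive definite form, and Theorem \ref{thm:main} applies.
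\end{proof}

In the rest of this section $F$ and $f$ are as in Theorem \ref{thm:main}, and $g,N,E$ refer to a ball $\U_r(x_0)\subset\Omega$.

\subsection{The domain-variations}

We need only the following consequence of \eqref{eq:I}.

\begin{proposition}\label{prop:poh}
For almost every $t>0$,
\[
\int_\Sp\sum_ia(\nabla g_i)\cdot\nabla_\Sp g_i\,d\omega=(m-1)\int_\Sp\sum_iF(\nabla g_i)\,d\omega\ge cN(t)^m .
\]
\end{proposition}

\begin{proof}
Take $\phi=\eta(t)(x-x_0)$ in \eqref{eq:I}, where $\eta$ vanishes near $t=0$ and is constant for large $t$. Then $D\phi=\eta I-\eta'\,\omega\otimes\omega$. The terms containing $\eta$ cancel, because $a(P)\cdot P=mF(P)$. Since $\eta'\in C_c^\infty(0,\infty)$ is arbitrary,
\[
\int_\Sp\sum_i\Big(a(\nabla g_i)\cdot\big((\nabla g_i\,\omega)\otimes\omega\big)-F(\nabla g_i)\Big)d\omega=0
\]
for almost every $t$. Now use $\nabla g_i=\nabla_\Sp g_i+(\nabla g_i\,\omega)\otimes\omega$ and $a(P)\cdot P=mF(P)$ once more.
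\end{proof}

\subsection{The range-variations}

We first enlarge the class of test functions.

\begin{lemma}\label{lem:test}
Identity \eqref{eq:O} holds for every $\psi$ that vanishes for $x$ outside a compact subset of $\Omega$ and is of one of the following types.
\begin{enumerate}
\item $\psi$ is smooth, $D_u\psi$ is bounded, and $|\psi|+|D_x\psi|\le A(1+|u|)$ for some constant $A$.
\item $\psi$ is smooth in $u$ with bounded $u$-derivatives of every order $\ge0$, each $\psi(\cdot,u)$ lies in $W^{1,m}$, and for some $H\in L^m$
\[
|D_x\psi(x,u)|\le H(x),\qquad |D_x\psi(x,u)-D_x\psi(x,u')|\le H(x)|u-u'| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply $\psi$ by a cut-off function of $u/R$ and let $R\to\infty$. The extra term is bounded by a multiple of $\sum_i\int_{\{|f_i|\ge R\}}|Df_i|^m$, which tends to zero.

For (2), mollify $\psi$ in $x$ and apply (1). For almost every $x$, the derivatives $D_x$ and $D_u$ of the mollified functions converge for all rational $u$, hence for all $u$ by the Lipschitz bounds. The $x$-derivatives are dominated by the maximal function of $H$, which lies in $L^m$. So we may pass to the limit.
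\end{proof}

Since $a$ is homogeneous of degree $m-1$, identity \eqref{eq:O} keeps its form in cylindrical coordinates, with $\nabla$ and $dt\,d\omega$ in place of $D$ and $dx$. It is therefore also satisfied by
\[
g^h(t,\omega)=g(t+h,\omega),\qquad h\ge0 .
\]
Take $\psi=\eta(t)u$, and let $\eta$ converge to the indicator function of a half-line. We obtain, for almost every $t$,
\begin{equation}\label{eq:cacc}
E(t)\le CN(t)^{m-1}\max_{\omega\in\Sp}|g(t,\omega)| .
\end{equation}

By H\"older's inequality, the integral of $N$ over an interval of length $L$ in $(\tau,\infty)$ is at most $L^{1-1/m}E(\tau)^{1/m}$. The key lemma improves this by a power of $L$. Put
\[
\gamma=\frac{\nu}{2\Lambda}\le\frac12,\qquad \delta=\frac{\gamma}{4m^2}.
\]

\begin{lemma}[Key Lemma]\label{lem:key}
For all $\tau\ge0$ and $L\ge1$,
\[
\int_{\tau+L}^{\tau+2L}N\,dt\le CL^{1-\frac1m-\delta}E(\tau)^{1/m}.
\]
\end{lemma}

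\begin{proof}
We may assume that $\tau=0$, that $L$ exceeds a large constant, and, after multiplying $f$ by a positive number, that $E(0)=L$. We must show that $\int_L^{2L}N\le CL^{1-\delta}$. Set
\[
K=L^\delta,\qquad \ell=L^{1/4},\qquad\lambda=L^{1/2}.
\]

\smallskip
\textbf{Step 1: Nearby sheets have nearly equal gradients.}
For $0\le h\le\ell$ let $y_{ij}=g_i-g_j^h$ and
\[
d(t,h)=\int_\Sp\ \sum_{(i,j):\ |y_{ij}|\le21^Q\lambda}|\nabla g_i-\nabla g_j^h|^m\,d\omega .
\]
This does not depend on the labelling of the sheets. We claim that
\begin{equation}\label{eq:inter}
\int_L^{2L}d(t,h)\,dt\le CL^{1-\gamma/2}.
\end{equation}

Let $\zeta:\R^n\to[0,1]$ be smooth and radial, with $\zeta=1$ on $\U_L(0)$, $\zeta=0$ outside $\U_{2L}(0)$, and $|D\zeta|\le C/L$. Define
\[
\chi(y)=\Big(1+\frac{|y|^2}{\lambda^2}\Big)^{-\gamma/2},\qquad\Psi(y)=\zeta(y)\chi(y)\,y .
\]
Then
\[
D\Psi=\zeta\chi\Big(I-\gamma\frac{y\otimes y}{\lambda^2+|y|^2}\Big)+\chi\,y\otimes D\zeta .
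\]
We have $|\Psi|\le CL^{1-\gamma/2}$, and the last term of $D\Psi$ has norm at most $CL^{-\gamma/2}$. Since $\gamma\Lambda=\nu/2$, the inequalities \eqref{eq:ell} give
\begin{equation}\label{eq:coer}
\begin{aligned}
&(a(P)-a(P'))\cdot\big(D\Psi(y)(P-P')\big)\\
&\qquad\ge\frac\nu2\,\zeta(y)\chi(y)|P-P'|^m-CL^{-\gamma/2}(|P|^m+|P'|^m).
\end{aligned}
\end{equation}

Choose $\eta\in C_c^\infty(L/2,5L/2)$ with $0\le\eta\le1$, $\eta=1$ on $[L,2L]$ and $|\eta'|\le C/L$. By Lemma \ref{lem:test}(2) and the chain rule, we may test the equation for $g$ with $\eta\sum_j\Psi(u-g_j^h)$ and the equation for $g^h$ with $\eta\sum_i\Psi(g_i-u)$. Subtracting, we get
\begin{align*}
&\iint\eta\sum_{i,j}\big(a(\nabla g_i)-a(\nabla g_j^h)\big)\cdot\big(D\Psi(y_{ij})(\nabla g_i-\nabla g_j^h)\big)\\
&\qquad=-\iint\sum_{i,j}\big(a(\nabla g_i)-a(\nabla g_j^h)\big)\cdot\big(\Psi(y_{ij})\otimes\nabla\eta\big).
\end{align*}
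The right-hand side is at most $CL^{-\gamma/2}\int_0^{3L}N^{m-1}\le CL^{1-\gamma/2}$. Now apply \eqref{eq:coer}, and note that $\zeta\chi\ge c$ for $|y|\le21^Q\lambda$. This proves \eqref{eq:inter}.

\smallskip
\textbf{Step 2: Testing with a frozen slice.}
For $s\in(L,2L)$ put
\[
M(s)=N(s)^m+\frac1\ell\int_s^{s+\ell}N^m\,dt,\qquad \Delta(s)=d(s,0)+\frac1\ell\int_0^\ell d(s,h)\,dh .
\]
Call $s$ \emph{good} if $M(s)\le K^m$. We show that for almost every good $s$
\begin{equation}\label{eq:slice}
N(s)^m\le C\Big(K^{m-1}\Delta(s)^{1/m}+\frac{K^m}{\ell}+\frac{K^{m+1}}{\lambda}\Big).
\end{equation}

Let $w=g(s,\cdot)$ and fix $\omega_0\in\Sp$. Apply Lemma \ref{lem:cluster} to $w(\omega_0)$ and $\lambda$, obtaining $\mu$ and $p_1,\dots,p_J$. As $\osc w\le CK<\mu/2$, all sheets of $w$ lie in the balls $\U_\mu(p_k)$, and the number of sheets in each ball is constant on $\Sp$. Let $v_k(\omega)$ be the average of the sheets in $\U_\mu(p_k)$, minus the value of this average at $\omega_0$. Then $\nabla_\Sp v_k$ is the average of the corresponding $\nabla_\Sp w_i$, and
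\[
\|v_k\|_{L^\infty(\Sp)}+\|\nabla_\Sp v_k\|_{L^m(\Sp)}\le CK .
\]
Choose $\theta_k\in C_c^\infty(\U_{3\mu}(p_k),[0,1])$ equal to $1$ on $\U_{2\mu}(p_k)$, with $|D\theta_k|\le C/\lambda$, and define
\[
\mathcal J(t)=\int_\Sp\sum_{k,i}\theta_k(g_i)\,a(\nabla g_i)\cdot\nabla_\Sp v_k\,d\omega .
\]
Two sheets of $w$ in the same ball are at distance at most $2\mu\le21^Q\lambda$. Proposition \ref{prop:poh} and H\"older's inequality therefore give
\begin{equation}\label{eq:J1}
\mathcal J(s)\ge cN(s)^m-CK^{m-1}d(s,0)^{1/m}.
\end{equation}

Choose $\eta\in C_c^\infty(s,s+\ell)$ with $\int\eta=1$, $0\le\eta\le C/\ell$ and $|\eta'|\le C/\ell^2$. Test the equation for $g$ with $\eta(t)\sum_k\theta_k(u)v_k(\omega)$. Differentiating $v_k$ produces $\int\eta\mathcal J$. Differentiating $\eta$ and $\theta_k$ produces the other two terms, and so
\begin{equation}\label{eq:J2}
\Big|\int\eta\mathcal J\,dt\Big|\le CK\int|\eta'|N^{m-1}dt+\frac{CK}{\lambda}\int\eta N^m\,dt\le C\Big(\frac{K^m}{\ell}+\frac{K^{m+1}}\lambda\Big).
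\end{equation}

It remains to compare $\mathcal J(t)$ with $\mathcal J(s)$ for $t\in(s,s+\ell)$. Let $c_0>0$ be a small constant. If $N(t)\le c_0\lambda$, then \eqref{eq:drift} gives
\[
\max_\omega\G(g(t,\omega),w(\omega))\le C(c_0\lambda+\ell K)<\mu,
\]
because $\ell K=L^{1/4+\delta}$. At each $\omega$ we may then label the sheets so that $|g_i(t,\omega)-w_i(\omega)|<\mu$. With this labelling $\theta_k(g_i(t,\omega))=\theta_k(w_i(\omega))$ for all $i,k$. By \eqref{eq:ell} and H\"older's inequality,
\[
|\mathcal J(t)-\mathcal J(s)|\le CK\,(N(t)+K)^{m-2}\,d(s,t-s)^{1/m}.
\]
If instead $N(t)>c_0\lambda$, then
\[
|\mathcal J(t)-\mathcal J(s)|\le CK\big(N(t)^{m-1}+K^{m-1}\big)\le CK\lambda^{-1}N(t)^m .
\]
Multiplying by $\eta$, integrating, and using $M(s)\le K^m$, we obtain
\[
\Big|\int\eta\mathcal J\,dt-\mathcal J(s)\Big|\le CK^{m-1}\Delta(s)^{1/m}+\frac{CK^{m+1}}\lambda .
\]
Together with \eqref{eq:J1} and \eqref{eq:J2}, this proves \eqref{eq:slice}.

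\smallskip
\textbf{Step 3: Summing over the slices.}
By \eqref{eq:inter}, $\int_L^{2L}\Delta\le CL^{1-\gamma/2}$. Integrate \eqref{eq:slice} over the good $s$. Since $\gamma/(2m)=2m\delta\le1/8$, we find
\[
\int_{\mathrm{good}}N^m\le CL\big(K^{m-1}L^{-\gamma/(2m)}+K^mL^{-1/4}+K^{m+1}L^{-1/2}\big)\le CLK^{-m}.
\]
Hence $\int_{\mathrm{good}}N\le CL/K$. At the remaining $s$ we have $N\le M^{1/m}\le K^{1-m}M$, and $\int_L^{2L}M\le2L$. They contribute at most $2L/K$. As $K=L^\delta$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first obtain a logarithmic modulus of continuity.

\begin{proposition}\label{prop:log}
Let $A=r^{-1}\|\,|f|\,\|_{L^m(\U_r(x_0))}+E(0)^{1/m}$. For all $t\ge1$,
\[
E(t)^{1/m}+\int_t^\infty N\le CA\,t^{-\delta}.
\]
\end{proposition}

\begin{proof}
Put
\[
X(L)=L^{1-1/m}E(L)^{1/m},\qquad Y(L)=A+\int_0^LN .
\]
For $s$ in a subset of $(0,1)$ of positive measure, $\max|g(s,\cdot)|+N(s)\le CA$. So \eqref{eq:drift} gives $\max|g(t,\cdot)|\le C(Y(t)+N(t))$ for almost every $t\ge1$.

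Given $L\ge1$, choose $t\in(L,2L)$ at which this bound and \eqref{eq:cacc} hold and at which $N(t)\le X(L)/L$. Since $E(2L)\le E(t)$, we get
\[
X(2L)^m\le CY(2L)X(L)^{m-1}+CL^{-1}X(L)^m .
\]
By Young's inequality there are constants $L_0,C_0\ge1$ such that
\begin{equation}\label{eq:X}
X(2L)\le\tfrac12X(L)+C_0Y(2L)\qquad\text{for }L\ge L_0 .
\end{equation}
Lemma \ref{lem:key}, with $\tau=L$ and $\tau=2L$, gives
\begin{equation}\label{eq:Y}
Y(4L)-Y(2L)=\int_{2L}^{4L}N\le CL^{-\delta}X(L).
\end{equation}
Let $Z(L)=\max\{X(L),2C_0Y(2L)\}$. By \eqref{eq:X} and \eqref{eq:Y}, $Z(2L)\le(1+CL^{-\delta})Z(L)$ for $L\ge L_0$. Since $Z(L_0)\le CA$, iteration shows that $X(2^jL_0)\le CA$ for all $j\ge0$. This bounds $E(t)$, because $\delta<1-1/m$. Summing \eqref{eq:Y} bounds $\int_t^\infty N$.
\end{proof}

The quantity $A$ includes the distances between the sheets. To remove them we split $f$ into clusters. Identity \eqref{eq:I} need not hold for each cluster separately \cite{HS24}, so, as in \cite{Lee26}, we work with families.

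Call $f^1,\dots,f^J$ a \emph{stationary family} if $f^k$ is $Q_k$-valued of class $\Y_m$, $\sum_kQ_k=Q$, each $f^k$ satisfies \eqref{eq:O}, and their sum satisfies \eqref{eq:I}. The sum is then $F$-stationary. Adding a constant vector to all sheets of one member preserves these properties and the energy density. Write $\mathcal E(\rho)=\int_{\U_\rho(0)}\sum_i|Df_i|^m$ for the energy of the sum $f$.

We claim that there is a constant $\rho_0\in(0,1)$ such that, for each stationary family on $\U_1(0)$, one of the following holds:
\begin{enumerate}
\item[(a)] $\mathcal E(\rho_0)\le\frac12\mathcal E(1)$;
\item[(b)] on $\U_{\rho_0}(0)$, some member splits, giving a stationary family with more members.
\end{enumerate}
We may assume that $\mathcal E(1)=1$. By Lemma \ref{lem:sob}(3), choose $T^k$ with $\|\G(f^k,T^k)\|_{L^m}\le C$, and translate each member so that $0\in\spt T^k$. Let $D$ be the largest diameter of the sets $\spt T^k$, attained for $k=1$, say. Then $\|\,|f|\,\|_{L^m}\le C(D+1)$. Let $\Gamma\ge1$ be a constant to be chosen.

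Suppose first that $D>\Gamma$. Apply Proposition \ref{prop:log} in the balls $\U_{1/2}(x)$ with $|x|<1/2$. By \eqref{eq:P}, Lemma \ref{lem:sob}(2) and $|Df^1|\le|Df|$, the function $f^1$ is continuous near the origin, and
\[
\osc_{\U_\rho(0)}f^1\le CD\,|\log\rho|^{-\delta}\qquad\text{for small }\rho .
\]
Put $\lambda=21^{-Q}D$, and fix a constant $\rho$ for which this oscillation is less than $\lambda/4$. At some point of $\U_\rho(0)$ we have $\G(f^1,T^1)\le C/\rho$. This is less than $\lambda/4$ if $\Gamma$ is a large enough constant, which we now fix. Thus $\G(f^1,T^1)<\lambda/2$ throughout $\U_\rho(0)$.

Apply Lemma \ref{lem:cluster} to $T^1$ and $\lambda$. It yields at least two centres, since $\mu<D$. On $\U_\rho(0)$ the sheets of $f^1$ stay in the separated balls $\U_\mu(p_k)$, so $f^1$ splits accordingly. Each part satisfies \eqref{eq:O}, as one sees by multiplying $\psi$ by a cut-off function of $u$. This is (b), for any $\rho_0\le\rho$.

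If $D\le\Gamma$, then Proposition \ref{prop:log} gives $\mathcal E(e^{-t})\le C\Gamma^mt^{-m\delta}$, and (a) holds for a small constant $\rho_0$. The claim is proved.

Start with the family consisting of $f$ alone, and apply the claim repeatedly after rescaling. Alternative (b) can occur at most $Q-1$ times. Hence the energy of $f$ in $\U_{\rho_0^Qr}(x)$ is at most half of its energy in $\U_r(x)$, for every ball $\U_r(x)\subset\Omega$. Iteration gives the decay estimate of Theorem \ref{thm:main}, and Lemma \ref{lem:sob}(4) gives the H\"older continuity. \qed

\section{Integrands depending on the values}

In this section $m=2$ and $Q=1$. Let $\mathcal N\subset\R^n$ be closed. Let $F(y,P)$ be defined for $y\in\mathcal N$ and $P\in\R^{n\times2}$. Assume that each $F(y,\cdot)$ satisfies Definition \ref{def:F} with the same $\nu,\Lambda$, and that $a=D_PF$ satisfies
\begin{equation}\label{eq:lip}
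|a(y,P)-a(y',P)|\le\Lambda|y-y'|\,|P| .
\end{equation}

\begin{theorem}\label{thm:single}
Let $\Omega\subset\R^2$ be open and let $u\in W^{1,2}(\Omega,\R^n)$ take values in $\mathcal N$. Suppose there are functions $b,b'$ with $|b|+|b'|\le\Lambda|Du|^2$ such that
\begin{align}
\int_\Omega a(u,Du)\cdot D\psi&=-\int_\Omega b\cdot\psi,\label{eq:O2}\\
\int_\Omega\big(a(u,Du)\cdot(Du\,D\phi)-F(u,Du)\Div\phi\big)&=-\int_\Omega b'\cdot\phi\label{eq:I2}
\end{align}
for all $\psi\in C_c^\infty(\Omega,\R^n)$ and $\phi\in C_c^\infty(\Omega,\R^2)$. Then $u$ is locally H\"older continuous. More precisely, there are $\epsilon,\alpha,C>0$, depending only on $n,\nu,\Lambda$, such that if $\U_r(x)\subset\Omega$, $r\le1$ and $\int_{\U_r(x)}|Du|^2\le\epsilon$, then
\[
\int_{\U_\rho(x)}|Du|^2\le C\Big(\frac\rho r\Big)^{2\alpha}\int_{\U_r(x)}|Du|^2\qquad\text{for }\rho\le r .
\]
\end{theorem}

No structure is required of $b$. The case $F=|P|^2$ includes stationary harmonic maps and conformal surfaces of bounded mean curvature. Lipschitz dependence of $F$ on $x$ is also covered: apply the theorem to the map $(u,x)$, adding the Dirichlet integrand for the new components.

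\begin{corollary}\label{cor:mfd}
Let $\mathcal N\subset\R^n$ be a smooth closed manifold, with nearest point projection $\Pi$. Let $F\in C^1(\R^n\times\R^{n\times2})$ satisfy the above hypotheses on $\mathcal N$, together with $|D_yF|\le\Lambda|P|^2$. If $u\in W^{1,2}(\Omega,\mathcal N)$ is critical for $\int F(u,Du)$ under all variations $\Pi(u+s\psi)$ and $u(x+s\phi(x))$, then $u$ is locally H\"older continuous.
\end{corollary}

\begin{proof}
Let $\pi_y$ be the orthogonal projection onto $T_y\mathcal N$, and put
\[
\tilde F(y,P)=F(y,\pi_yP)+|P-\pi_yP|^2 .
\]
This integrand satisfies the hypotheses with new constants, and $\tilde a(u,Du)=\pi_ua(u,Du)$. The range-variations give
\[
\int\big(a(u,Du)\cdot D(\pi_u\psi)+D_yF(u,Du)\cdot\pi_u\psi\big)=0 .
\]
Since $D(\pi_u\psi)=\pi_uD\psi+O(|Du||\psi|)$, this is \eqref{eq:O2} for $\tilde F$. The domain-variations give \eqref{eq:I2} with $b'=0$, and this identity is the same for $F$ and $\tilde F$.
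\end{proof}

\begin{remark}
\normalfont
The corollary applies to the Oseen--Frank integrand
\[
k_1(\Div u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2+k_0\big(\tr(Du\,Du)-(\Div u)^2\big)
\]
for maps from a planar domain to the unit sphere of $\R^3$, with arbitrary $k_1,k_2,k_3>0$. The last term is a null Lagrangian, so we may take $k_0=\min\{k_1,k_2,k_3\}$, and then the integrand is a positive definite quadratic form in $Du$ \cite{HKL86}. It also applies to $\|\partial_1u\|_u^2+\|\partial_2u\|_u^2$ for a smooth, strongly convex Finsler metric, extended to ambient vectors by adding the square of the normal component.
\end{remark}

Let $Z=\R\times\Sp$ and $Z_k=[k,k+1]\times\Sp$, and let $D_s$ denote a disc of radius $s\le1$ in the flat metric of $Z$. We need an estimate for a linear system with measurable coefficients.

\begin{lemma}\label{lem:dual}
Let $B$ be a measurable field of symmetric operators on $\R^{n\times2}$, defined on $Z$, with eigenvalues in $[c,C]$. Let $\Phi$ have compact support and satisfy $\|\Phi(t,\cdot)\|_{L^2(\Sp)}\le1$ for almost every $t$. Then there is a bounded function $\varphi$ with $\nabla\varphi\in L^2(Z)$ such that
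\begin{equation}\label{eq:dual}
\iint B\nabla\varphi\cdot\nabla\chi=\iint\Phi\cdot\nabla\chi\qquad\text{whenever }\nabla\chi\in L^2(Z).
\end{equation}
Moreover, with constants $\beta\in(0,1)$ and $C$ independent of $\Phi$,
\begin{equation}\label{eq:morrey}
\iint_{D_s}|\nabla\varphi|^2\le Cs^{2\beta},\qquad\osc_{Z_k}\varphi\le C .
\end{equation}
\end{lemma}

\begin{proof}
The Lax--Milgram theorem gives a solution, unique up to a constant. Let $\bar\varphi(t)$ be its mean over $\Sp$, and let $w(t)=e^{-\kappa|t-t_0|}$. Test with $\chi=w(\varphi-\bar\varphi)+\int_0^tw\bar\varphi'$, for which
\[
\nabla\chi=w\nabla\varphi+(\varphi-\bar\varphi)\otimes\nabla w .
\]
By Poincar\'e's inequality on circles, if $\kappa>0$ is a small constant then
\begin{equation}\label{eq:agmon}
\iint w|\nabla\varphi|^2\le C\iint w|\Phi|^2\le C .
\end{equation}
Next, Caccioppoli's and Poincar\'e's inequalities give, for concentric discs,
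\[
\iint_{D_s}|\nabla\varphi|^2\le C\iint_{D_{2s}\setminus D_s}|\nabla\varphi|^2+C\iint_{D_{2s}}|\Phi|^2,
\]
and the last integral is at most $4s$. Hole-filling \cite{Wid71} and \eqref{eq:agmon} yield the first estimate in \eqref{eq:morrey}. The second follows by Morrey's Dirichlet growth theorem. Finally, the middle term of \eqref{eq:agmon} decays exponentially as $|t_0|\to\infty$. So the means of $\varphi$ over $Z_k$ converge as $k\to\pm\infty$, and $\varphi$ is bounded.
\end{proof}

Now let $u$ be as in Theorem \ref{thm:single}, and use cylindrical coordinates in a ball $\U_r(x_0)\subset\Omega$ with $r\le1$. Write $g$ for $u$, and put $E=E(0)$ and $\sigma=a(g,\nabla g)$. Absorbing the factor $|x-x_0|^2$ into $b$, we have
\begin{equation}\label{eq:Ocyl}
\iint\sigma\cdot\nabla\chi=-\iint b\cdot\chi,\qquad|b|\le\Lambda|\nabla g|^2 .
\end{equation}
This holds for every bounded $\chi$ with $\nabla\chi\in L^2(Z)$ that vanishes for $t\le0$, because such functions correspond to elements of $W_0^{1,2}\cap L^\infty(\U_r(x_0))$. The next lemma replaces Step 1 of the key lemma.

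\begin{lemma}\label{lem:dil}
For every $h\in[0,1]$,
\[
\int_1^\infty\|\nabla g^h(t,\cdot)-\nabla g(t,\cdot)\|_{L^2(\Sp)}\,dt\le C(\sqrt E+E).
\]
\end{lemma}

\begin{proof}
Let $z=g^h-g$. Integrating $\partial_tg$ shows that
\begin{equation}\label{eq:z}
\|z\|_{W^{1,2}(Z_k)}\le C\|\nabla g\|_{L^2(Z_k\cup Z_{k+1})},\qquad k\ge0 .
\end{equation}
Put $q=a(g^h,\nabla g^h)-a(g^h,\nabla g)$. Where $\nabla z\ne0$, define
\[
B=I-\frac{\nabla z\otimes\nabla z}{|\nabla z|^2}+\frac{q\otimes q}{q\cdot\nabla z},
\]
and set $B=I$ elsewhere on $Z$. Then $B\nabla z=q$. Since $q\cdot\nabla z\ge\nu|\nabla z|^2$ and $|q|\le\Lambda|\nabla z|$, the eigenvalues of $B$ lie between two positive constants. By \eqref{eq:lip},
\[
\sigma^h-\sigma=B\nabla z+R,\qquad|R|\le\Lambda|z|\,|\nabla g| .
\]

Fix $T>1$. Let $\Phi=\nabla z/\|\nabla z(t,\cdot)\|_{L^2(\Sp)}$ for those $t\in(1,T)$ at which the denominator is nonzero, and $\Phi=0$ otherwise. Take $\varphi$ from Lemma \ref{lem:dual}, normalized so that $|\varphi|\le C$ on $Z_0$. Let $\eta(t)$ be smooth, with $\eta=0$ for $t\le0$ and $\eta=1$ for $t\ge1$, and put $\chi=\eta\varphi$. Testing \eqref{eq:dual} with $\eta z$ gives
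\[
\int_1^T\|\nabla z\|_{L^2(\Sp)}\,dt=\iint B\nabla\varphi\cdot\nabla(\eta z)\le\iint B\nabla z\cdot\nabla\chi+C\sqrt E .
\]
Here the terms containing $\nabla\eta$ are supported in $Z_0$ and were estimated by \eqref{eq:z}.

By \eqref{eq:Ocyl} and the oscillation bound in \eqref{eq:morrey},
\[
\Big|\iint(\sigma^h-\sigma)\cdot\nabla\chi\Big|=\Big|\iint b\cdot\big(\chi(t-h,\omega)-\chi(t,\omega)\big)\Big|\le CE .
\]
To estimate the term with $R$, use the pointwise bound of $|z|$ by the Riesz potential of $|z|+|\nabla z|$, followed by the Cauchy--Schwarz inequality:
\[
|z(p)|^2\le C\iint_{Z_k}(|z|^2+|\nabla z|^2)(p')\,\mathrm{dist}(p,p')^{-\beta}\,dp'\qquad\text{for a.e. }p\in Z_k .
\]
The first estimate in \eqref{eq:morrey} holds for $\chi$ too, so $\iint_{Z_k}\mathrm{dist}(p,p')^{-\beta}|\nabla\chi(p)|^2dp\le C$. Hence $\|\,|z||\nabla\chi|\,\|_{L^2(Z_k)}\le C\|z\|_{W^{1,2}(Z_k)}$, and by \eqref{eq:z}
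\[
\iint|R||\nabla\chi|\le C\sum_{k\ge0}\|\nabla g\|_{L^2(Z_k)}\|z\|_{W^{1,2}(Z_k)}\le CE .
\]
Combine the last estimates and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
The proof of Proposition \ref{prop:poh}, applied to \eqref{eq:I2}, has an error term bounded by $\int_{\U_{re^{-s}}(x_0)}|b'||x-x_0|$. It gives, for almost every $s$,
\begin{equation}\label{eq:poh2}
\int_\Sp\sigma(s,\omega)\cdot\nabla_\Sp g(s,\omega)\,d\omega\ge cN(s)^2-\Lambda e^{-s}E .
\end{equation}
Let $v$ be $g(s,\cdot)$ minus its mean, so that $\|v\|_{L^\infty}+\|\nabla_\Sp v\|_{L^2}\le CN(s)$. Let $\chi=\eta(t)v(\omega)$, where $\eta\in C_c^\infty(s,s+1)$, $\int\eta=1$ and $|\eta|+|\eta'|\le C$. Since $\int\eta'=0$, the left-hand side of \eqref{eq:poh2} equals $\iint\sigma(s,\omega)\cdot\nabla\chi\,dt\,d\omega$. By \eqref{eq:Ocyl} it is therefore at most
\[
CN(s)\Big(\int_0^1\|\sigma(s+h,\cdot)-\sigma(s,\cdot)\|_{L^2(\Sp)}\,dh+\int_s^{s+1}N^2\Big).
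\]
By \eqref{eq:ell}, \eqref{eq:lip} and \eqref{eq:drift}, the norm in this expression is at most
\[
\Lambda\|\nabla g^h(s,\cdot)-\nabla g(s,\cdot)\|_{L^2(\Sp)}+CN(s)\Big(N(s)+N(s+h)+\int_s^{s+1}N\Big).
\]
It follows that
\[
N(s)\le C\Big(\int_0^1\|\nabla g^h(s,\cdot)-\nabla g(s,\cdot)\|_{L^2(\Sp)}dh+N(s)^2+\int_s^{s+1}N^2+e^{-s/2}\sqrt E\Big).
\]
Integrating over $s>1$ and using Lemma \ref{lem:dil}, we obtain
\[
\int_1^\infty N\le C(\sqrt E+E).
\]

This holds for every centre. If $\int_{\U_r(x)}|Du|^2\le\epsilon\le1$, then \eqref{eq:P} and Lemma \ref{lem:sob}(2) show that the essential oscillation of $u$ on $\U_{r/20}(x)$ is at most $C\sqrt\epsilon$. For $2\rho\le r/20$, test \eqref{eq:O2} with $\zeta^2(u-\bar u)$, where $\zeta$ cuts off between $\U_\rho(x)$ and $\U_{2\rho}(x)$, and $\bar u$ is the mean over the annulus between them. If $\epsilon$ is small, the term containing $b$ can be absorbed, and
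\[
\int_{\U_\rho(x)}|Du|^2\le C\int_{\U_{2\rho}(x)\setminus\U_\rho(x)}|Du|^2 .
\]
Hole-filling gives the decay estimate, and Lemma \ref{lem:sob}(4) completes the proof.
\end{proof}

\section{Discontinuous stationary functions}

We now show that the homogeneity assumptions cannot be removed. Identify $\R^{2k}$ with the $k\times2$ matrices $X=(X_{jb})$. For maps $u:\R^{2k}\to\R^2$ and $\kappa>0$, define the positive definite quadratic integrand
\[
F_\kappa(Du)=|Du|^2+\kappa\sum_{j=1}^k\Big(\frac{\partial u^1}{\partial X_{j1}}+\frac{\partial u^2}{\partial X_{j2}}\Big)^2 .
\]
Let $\sigma_1\ge\sigma_2\ge0$ be the singular values of $X$. Off the cone $\Sigma=\{\sigma_1=\sigma_2\}$, let $e_1$ be a unit eigenvector of $X^{T}X$ for the eigenvalue $\sigma_1^2$. It is defined up to sign.

\begin{theorem}\label{thm:examples}
\begin{enumerate}
\item Suppose that $k\ge3$ is fixed and $\kappa$ is large, or that $\kappa>0$ is fixed and $k$ is large. Then there is a nonzero $F_\kappa$-stationary function $f:\R^{2k}\to\mathbf Q_2(\R^2)$, locally of class $\Y_2$, which is homogeneous of negative degree. For $k=4$ and $\kappa=2$, the bounded discontinuous function
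\[
f=[\![u]\!]+[\![-u]\!],\qquad u=\sqrt{1-\sigma_2^2/\sigma_1^2}\;e_1,
\]
is $F_\kappa$-stationary.
\item There is a smooth integrand $F(y,P)$ on $\R^2\times\R^{2\times2}$ that satisfies \eqref{eq:ell} with $m=2$, \eqref{eq:lip} and $|D_yF|\le\Lambda|P|^2$, but is not homogeneous in $P$, for which $u=\exp(i\log\log(1/|x|))$ is stationary near the origin of $\R^2$.
\end{enumerate}
\end{theorem}

Adding variables to (1) gives unbounded examples in every dimension $m\ge6$. The map in (2) is Frehse's \cite{Fre73}. Negative exponents for the Dirichlet problem for higher-order equations in cones were found by Maz'ya and Nazarov \cite{MN86}; in (1), the domain-variations must vanish as well.

\begin{proof}[Proof of (1)]
\textbf{Step 1: Reduction to a scalar equation.}
Write $x=\sigma_1$, $y=\sigma_2$, $\Delta=x^2-y^2$ and $X=x\,p_1\otimes e_1+y\,p_2\otimes e_2$, with orthonormal pairs $p_1,p_2\in\R^k$ and $e_1,e_2\in\R^2$. First-order perturbation theory for $X^TX$ gives
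\[
Dx=p_1\otimes e_1,\qquad Dy=p_2\otimes e_2,\qquad De_1=e_2\otimes\frac{x\,p_1\otimes e_2+y\,p_2\otimes e_1}{\Delta}.
\]
For $u=\varphi(x,y)e_1$ it follows that
\[
F_\kappa(Du)=\varphi_x^2+\varphi_y^2+\frac{x^2+y^2}{\Delta^2}\varphi^2+\kappa\Big(\varphi_x+\frac{x\varphi}\Delta\Big)^2 .
\]
The push-forward of Lebesgue measure to the variables $(x,y)$ is a constant multiple of $\Delta w\,dx\,dy$, where $w=(xy)^{k-2}$. Substituting $\varphi=\Delta^{-1/2}U$, we find
\[
F_\kappa(Du)\,\Delta w=w\big((1+\kappa)U_x^2+U_y^2\big)-\partial_x\Big(\frac{wxU^2}\Delta\Big)+\partial_y\Big(\frac{wyU^2}\Delta\Big).
\]
The corresponding Euler--Lagrange equation is
\begin{equation}\label{eq:red}
(1+\kappa)\Big(U_{xx}+\frac{k-2}xU_x\Big)+U_{yy}+\frac{k-2}yU_y=0 .
\end{equation}
The integrand is invariant under $G=O(k)\times O(2)$, with the second factor acting also on the range. The element reversing $p_2$ and $e_2$ fixes $X$ and $u$. Hence the Euler--Lagrange operator of $F_\kappa$, applied to $u$, is again of the form $h(x,y)e_1$. So \eqref{eq:red} implies the full Euler--Lagrange system where $x>y>0$.

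\smallskip
\textbf{Step 2: Solving the scalar equation.}
For $(s',s'')\in\R^{k-1}\times\R^{k-1}$ put $x=\sqrt{1+\kappa}\,|s'|$ and $y=|s''|$. Then \eqref{eq:red} is Laplace's equation in the cone $\{|s''|<\sqrt{1+\kappa}\,|s'|\}$. Let $U$ be the positive homogeneous harmonic function that vanishes on the boundary of this cone. It depends only on $(x,y)$, and its degree $d>0$ satisfies $d(d+2k-4)=\lambda_1$, where $\lambda_1$ is the first Dirichlet eigenvalue of the spherical cross-section.

For fixed $k\ge3$, $\lambda_1\to0$ as $\kappa\to\infty$, because the set $\{s'=0\}$ has zero capacity in the sphere. For fixed $\kappa$, $\lambda_1\to0$ as $k\to\infty$. Indeed, $|s''|^2$ concentrates at $1/2$ on the unit sphere, and we may use a fixed cut-off function of $|s''|^2$ as a test function. In both cases $d<1$. For $k=4$ and $\kappa=2$, the function $U=(x^2-y^2)/x$ solves \eqref{eq:red}, with $d=1$.

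Let $u=\Delta^{-1/2}Ue_1$ and $f=[\![u]\!]+[\![-u]\!]$, with $f=2[\![0]\!]$ on $\Sigma$. This function is homogeneous of degree $d-1>-1$. Since $U$ is a smooth function of $(x,y^2)$, the branches of $u$ are smooth solutions everywhere off $\Sigma$. The set $\Sigma\setminus\{0\}$ is a submanifold of codimension two, and $\rho=x-y$ is comparable to the distance from it. Locally away from the origin,
\[
|u|\le C\rho^{1/2},\qquad|Du|\le C\rho^{-1/2}.
\]
Thus $f$ is locally of class $\Y_2$.

\smallskip
\textbf{Step 3: Stationarity across $\Sigma$.}
Cutting off a test function in $\U_\epsilon(0)$ produces errors $O(\epsilon^{2k+2d-5})$, so we may assume that test functions vanish near the origin. Let $\zeta_\epsilon$ be a function of $\rho$ with $\zeta_\epsilon=0$ for $\rho<\epsilon$, $\zeta_\epsilon=1$ for $\rho>2\epsilon$, and $|\zeta_\epsilon'|\le C/\epsilon$. On compact sets, $\{\rho<2\epsilon\}$ has measure $O(\epsilon^2)$.

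Identity \eqref{eq:O} holds for $\zeta_\epsilon\psi$. Since $a$ is linear, the term containing $D\zeta_\epsilon$ has integrand bounded by
\[
C\epsilon^{-1}|Du|\,|\psi(X,u)-\psi(X,-u)|\le C\epsilon^{-1}|Du||u|\le C\epsilon^{-1}.
\]
Its integral tends to zero, which proves \eqref{eq:O}.

To prove \eqref{eq:I} we may average $\phi$ over $G$, and so assume that it is equivariant. The only vectors fixed by the stabilizer of $X\in\Sigma\setminus\{0\}$ are the multiples of $X$. Hence $\phi=\phi_0(X)X+O(\rho)$, with $\phi_0$ smooth. By homogeneity, $Du\,\phi=O(\rho^{1/2})$ and $\phi\cdot D\rho=O(\rho)$. Identity \eqref{eq:I} holds for $\zeta_\epsilon\phi$, because $u$ is a smooth solution off $\Sigma$. The term containing $D\zeta_\epsilon$ has integrand bounded by
\[
C\epsilon^{-1}\big(|Du|\,|Du\,\phi|+|Du|^2|\phi\cdot D\rho|\big)\le C\epsilon^{-1},
\]
and its integral again tends to zero.
\end{proof}

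\begin{proof}[Proof of (2)]
Identify the range with $\mathbb C$, and put $t=\log(1/|x|)$. Then $u=t^{i}$ satisfies
\[
|Du|=e^t/t,\qquad u_{x_1x_1}+u_{x_2x_2}=-(1+i)|Du|^2u .
\]
Given $\epsilon>0$, choose a smooth function $\vartheta$ on $[0,\infty)$, constant near $0$, such that $\vartheta(e^t/t)=\log t$ for large $t$ and $|s\vartheta'(s)|+|s^2\vartheta''(s)|\le\epsilon$ for all $s$. This is possible because, for the prescribed function, both quantities tend to zero as $s\to\infty$. Let $\Pi:\mathbb C\to\mathbb C$ be smooth and compactly supported, with $|\Pi|\le1.05$ and $\Pi(y)=y$ near the unit circle. Define
\begin{gather*}
V(s)=-(1+i)s^2e^{i\vartheta(s)},\qquad W(s)=\int_0^s\big(3\tau-\tau^2\vartheta'(\tau)\big)\,d\tau,\\
F(y,P)=W(|P|)+\Pi(y)\cdot V(|P|).
\end{gather*}
The eigenvalues of $D_P^2F$ differ from $3$ by at most $2\sqrt2\cdot1.05+C\epsilon$, which is less than $3$ for small $\epsilon$. This gives \eqref{eq:ell}, and the other two bounds are immediate.

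For small $|x|\ne0$ and $s=|Du|$ we have $u=e^{i\vartheta(s)}$ and $W'(s)+u\cdot V'(s)=s$. Hence $a(u,Du)=Du$, while $D_yF(u,Du)=V(s)$ is the Laplacian of $u$. So $u$ solves the Euler--Lagrange system off the origin. Both variational identities therefore hold for test functions supported away from the origin.

Identity \eqref{eq:O2}, with $b=D_yF$, extends across the origin because $|x||Du|\to0$. For \eqref{eq:I2}, with $b'=0$, write $\phi=\phi(0)+O(|x|)$ and use a radial cut-off at scale $\rho$. The tensor $Du^Ta(u,Du)-F(u,Du)I$ is even in $x$, so $\phi(0)$ contributes nothing to the error. The remaining error is at most $C\int_{\U_{2\rho}(0)}|Du|^2$, which tends to zero.
\end{proof}

\end{document}
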